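\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brho}{\bar\rho}
\newcommand{\ml}{\langle}
\newcommand{\mr}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title{The Ricci flow beyond $2$-positive curvature operators}
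\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Hamilton proved that the normalized Ricci flow converges to a metric of
constant curvature on compact three-manifolds of positive Ricci curvature
\cite{H1} and on compact four-manifolds with positive curvature operator
\cite{H2}. B\"ohm and Wilking \cite{BW} reached this conclusion in all
dimensions for $2$-positive curvature operators. Following his work with
Schoen \cite{BS}, Brendle \cite{B1} weakened the hypothesis to PIC1, which
means that $M\times\R$ has positive isotropic curvature. To our knowledge
this is still the best convergence theorem containing that of \cite{BW}. The
norm pinching conditions of \cite{Hu,Ma,Ni} do not contain $2$-positivity. If
$M$ itself has positive isotropic curvature, the flow may form necks and one
needs surgery, see \cite{B2} and, for all dimensions, \cite{BT}.

In this paper we prove convergence under hypotheses which are strictly weaker
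than PIC1 and which allow negative isotropic curvature. Let
$\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the curvature operator
$R$, normalized to be the identity $I$ on the unit sphere. For real $k\ge1$ put
\[
 \sigma_k(R)=\tfrac1k\bigl(\lambda_1+\dots+\lambda_{\lfloor k\rfloor}
 +(k-\lfloor k\rfloor)\lambda_{\lfloor k\rfloor+1}\bigr),
\]
so that $R$ is $k$-positive if $\sigma_k(R)>0$. The PIC1 condition has a
similar extension. Call $\pi$ a \emph{test projection} if it is the
orthogonal projection of $\Lambda^2\R^n$ onto the plane spanned by
\[
 e_1\wedge e_3-t\,e_2\wedge e_4\quad\text{and}\quad
 e_2\wedge e_3+t\,e_1\wedge e_4
\]
for an orthonormal four-frame and some $t\in[0,1]$. Let $\cX_k$ be the set of
nonnegative combinations $X$ of test projections with $X\le I$ and $\tr X=k$,
and put
\[
 \mu_k(R)=\tfrac1k\min_{X\in\cX_k}\tr(RX).
\]
Then $\mu_k\ge\sigma_k$, and $\mu_2>0$ is precisely PIC1. We write $\Ric_0$
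for the traceless Ricci tensor, $|\cdot|$ for the Hilbert--Schmidt norm and
$\|\cdot\|$ for the operator norm. Manifolds are connected.

\begin{mainthm}\label{thm1}
For each $n\ge5$ there is a constant $C_n$ with the following property. Let
$(M^n,g)$ be compact, let $\eps\in[0,1]$, and suppose that one of the
inequalities
\begin{enumerate}
\item[(a)] $\mu_{2+\eps}(R)>C_n\,\eps\,\bigl(|\Ric_0|+\eps|R|\bigr)$,
\item[(b)] $\mu_{2+\eps}(R)>C_n\,\eps^2\max_M|R|$
\end{enumerate}
holds on all of $M$. Then the normalized Ricci flow starting at $g$ converges
to a metric of constant positive sectional curvature.
\end{mainthm}

The case $\eps=0$ is Brendle's theorem, which we use in the proof. For every
small $\eps>0$ there are metrics which satisfy (a) and (b) and have negative
isotropic curvature somewhere. The theorem is false for $n=4$. Both facts are
explained in Remark~\ref{rem}.

If the curvature operator itself is used, $k$ can grow linearly with the
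dimension, and the constants are explicit.

\begin{mainthm}\label{thm2}
Let $(M^n,g)$ be compact, $n\ge4$, and let $k\ge2$. Suppose that one of the
following holds on all of $M$:
\begin{enumerate}
\item[(a)] $k\le\frac23(n-1)$ and
$\displaystyle\sigma_k(R)>\frac{3+\sqrt n}{n-2}\,|\Ric_0|$,
\item[(b)] $k<\frac n2$ and
$\displaystyle\sigma_k(R)>\frac{5}{n-2}\sqrt{\frac{n}{n-2k}}\;\|\Ric_0\|$.
\end{enumerate}
Then the normalized Ricci flow starting at $g$ converges to a metric of
constant positive sectional curvature.
\end{mainthm}

The closest earlier results come from the Bochner technique. Petersen and
Wink \cite{PW} showed that $\lceil n/2\rceil$-positivity forces the Betti
numbers $b_1,\dots,b_{n-1}$ to vanish, and raised the question whether such
manifolds are diffeomorphic to space forms. They also proved that compact
$\lfloor\frac{n-1}2\rfloor$-positive Einstein manifolds have constant
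curvature. Li and Petersen \cite{LP} recently showed that compact
$\frac23(n-1)$-nonnegative Einstein manifolds are locally symmetric. Thus the
Einstein case of Theorem~\ref{thm2} is not new. What is new is that the
Einstein equation can be replaced by a pointwise inequality. For $n\ge6$ the
range in (a) includes $k=\lceil n/2\rceil$, and in no dimension can it be
enlarged by Hamilton's method, see Remark~\ref{rem}.

One would like to drop the right hand sides in these theorems. This is
impossible: the number $2$ in the theorem of B\"ohm and Wilking is optimal.

\begin{mainthm}\label{thm3}
For each $n\ge4$ and each $k>2$ there is a metric on $\Sph^n$ with
$k$-positive curvature operator whose Ricci flow becomes singular in finite
time while the curvature at some point stays bounded. In particular, the
normalized flow does not converge to a metric of constant curvature.
\end{mainthm}

The proofs of Theorems~\ref{thm1} and~\ref{thm2} follow the scheme of
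\cite{BW}. We construct families of convex cones which are invariant under
Hamilton's ordinary differential equation
\[
 \frac{dR}{dt}=Q(R):=R^2+R^\#,
\]
using the linear maps $\ell_{a,b}$ introduced there. The parameter of our
families is $k$. The main new estimate says that at the boundary of
$\{\mu_{2+\eps}\ge0\}$ the vector field $Q$ points outward by no more than
$O(\eps^2)$. For Theorem~\ref{thm2} we use a sharp bound for the growth of
the trace of the negative part of $R$. In case (b) we combine two maps
$\ell_{0,b}$, one of which reverses the sign of $\Ric_0$. This controls both
ends of the Ricci spectrum. The idea of following the negative part along the
flow is familiar from \cite{BCW}, and cones defined by auxiliary variables
occur in \cite{B2}.

\section{Algebraic Preliminaries}

We identify $\Lambda^2\R^n$ with $\so(n)$ so that the $e_i\wedge e_j$, $i<j$,
are orthonormal, and put $d=\binom n2$. Let $S^2(\so(n))$ be the space of
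selfadjoint endomorphisms with $\ml A,B\mr=\tr AB$, and let $S^2_B(\so(n))$
be the subspace of curvature operators. For an orthonormal basis
$(\omega_\alpha)$ of $\so(n)$ Hamilton's product is given by
\begin{equation}\label{sharp}
 \ml A\#B,E\mr=\tfrac12\sum_{\alpha,\beta}
 \bigl\ml E[A\omega_\alpha,B\omega_\beta],[\omega_\alpha,\omega_\beta]\bigr\mr,
 \qquad A^\#=A\#A.
\end{equation}
This expression is symmetric in $A,B,E$, and it is nonnegative if all three
operators are. For symmetric endomorphisms $A,B$ of $\R^n$ put
$(A\wedge B)(x\wedge y)=\frac12(Ax\wedge By+Bx\wedge Ay)$ and
$(R*A)_{ij}=\sum_{p,q}R_{ipjq}A_{pq}$. We often write $t$ for $t\id$. By
\cite[Sections 1 and 2]{BW}, curvature operators satisfy
\begin{equation}\label{basic}
\begin{gathered}
 R+R\#I=\Ric\wedge\id,\qquad \Ric(Q(R))=R*\Ric,\\
 Q(R+tI)=Q(R)+2t\Ric\wedge\id+(n-1)t^2I.
\end{gathered}
\end{equation}

Given $U\in S^2_B(\so(n))$, write $\Ric(U)=\brho+Z$ with $Z$ traceless, put
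$s=|Z|^2/n$, and let
\[
 \ell_{a,b}(U)=U+2a\brho I+2b\,Z\wedge\id,\qquad \beta=2b+(n-2)b^2.
\]
This map multiplies $\brho$ by $1+2(n-1)a$ and $Z$ by $1+(n-2)b$. Suppose it
is invertible. By \cite[Theorem 2]{BW}, if $R=\ell_{a,b}(U)$ moves with
velocity $Q(R)$, then $U'=Q(U)+D$, where
\begin{align}
 D&=\beta\Ric\wedge\Ric+2b^2Z^2\wedge\id
   +\tfrac{2-4b-n(n-2)b^2}{1+(n-1)\beta}\,b^2s\,I&&\text{if }2a=\beta,\label{D1}\\
 D&=\beta\,Z\wedge Z+2b^2Z^2\wedge\id+(\beta-2b^2)s\,I&&\text{if }a=0.\label{D2}
\end{align}
In the second case, taking Ricci tensors gives
\begin{equation}\label{Zprime}
 Z'=U*Z+\brho Z-s-2b(Z^2-s).
\end{equation}

Let $\cP\subset S^2(\so(n))$ be the cone of all $P$ with $\ml P,\pi\mr\ge0$
for every test projection $\pi$. The curvature operators in $\cP$ form the
closed PIC1 cone. They satisfy $|R|\le C(n)\tr R$. The identity is an
average of test projections with respect to a measure of full support, up to
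a factor. Hence Slater's condition holds in the definition of $\mu_k$ for
$0<k<d$, and convex duality gives
\begin{equation}\label{dual}
 k\mu_k(R)=\max\{kw-\tr N\mid w\in\R,\ N\ge0,\ R-wI+N\in\cP\}.
\end{equation}
In particular $k\mu_k(R)$ is convex in $k$, so $\mu_k(R)$ is continuous in
$(k,R)$. It is concave in $R$, and $\mu_k(R)\le\tr R/d\le|R|$.

For a concave or convex function $F$ we write $dF_U$ for the one-sided
directional derivative at $U$. If $F$ is the minimum of a compact family of
linear functions, then $dF_U$ is the minimum of those which are active at
$U$. Suppose a set is defined by finitely many concave inequalities $F\ge0$.
A vector on which $dF_U>0$ for all active $F$ lies in the interior of the
tangent cone at $U$.

The next lemma is a skew symmetric version of a lemma of Z.~Lu \cite{ZL},
compare \cite{G}. For an endomorphism $J$ of $\so(n)$ put
\[
 \Phi(J)=\tr(J^*J-I)_+=\max_{\Pi}\bigl(|J\Pi|^2-\tr\Pi\bigr),
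\]
where $\Pi$ runs over all orthogonal projections. This function is convex.

\begin{lem}\label{lem:ad}
If $|\omega|=1$, then $\|\ad_\omega\|^2\le2$ and $\Phi(\ad_\omega)\le2$.
\end{lem}

\begin{proof}
Write $\omega=\sum t_i\,e_{2i-1}\wedge e_{2i}$ with $t_i\ge0$ and
$\sum t_i^2=1$. The eigenvalues of $\ad_\omega^*\ad_\omega$ above $1$ are
among the numbers $(t_i+t_j)^2\le2$, $i<j$, each occurring twice. If
$(t_i+t_j)^2>1$, then $t_i^2+t_j^2>\frac12$. So any two such pairs meet, and
the pairs form a star or a triangle. For a star with $p$ edges, the inequality
$(t_i+t_j)^2\le(1+\frac1p)t_i^2+(1+p)t_j^2$ bounds the sum of the
$(t_i+t_j)^2$ by $p+1$. For a triangle the sum is at most $4$. In both cases
it exceeds the number of pairs by at most $1$.
\end{proof}

\section{New Estimates for the Quadratic Term}

In the first three statements $n\ge5$, $k=2+\eps$ with $0\le\eps\le\frac14$,
and $C$ denotes constants which depend only on $n$. We shall use the concave
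function
\[
 \tau(R)=\min_{|e|=1}\min\Bigl\{\Ric(e,e),\ \frac{\scal-2\Ric(e,e)}{n-2}\Bigr\}.
\]
It satisfies $\tau(R+tI)=\tau(R)+(n-1)t$ and
$\brho-C|\Ric_0|\le\tau\le\brho$.

\begin{lem}\label{lem:basic}
Let $S$ be a curvature operator with $\mu_k(S)\ge0$, and let $(w,N)$ be a
maximizer in \eqref{dual} for $S$. Then
\[
 0\le w\le C\tr S,\qquad S+\tfrac\eps2wI\in\cP,\qquad |S|\le C\tr S,
 \qquad\tau(S)\ge0.
\]
\end{lem}

\begin{proof}
We have $S=wI+P-N$ with $P\in\cP$ and $0\le\tr N\le kw$. Hence
$\tr S\ge(d-k)w\ge0$, and $\ml S,\pi\mr\ge2w-\tr N\ge-\eps w$ for all test
projections. This gives the first three claims. The projections onto
$e\wedge\R^n$ and onto $\Lambda^2e^\perp$ are positive combinations of test
projections and have trace at least $k$. So positive multiples of them lie in
$\cX_k$, which gives the last claim.
\end{proof}

\begin{prop}\label{prop:key}
Let $S$ be a curvature operator with $\mu_k(S)=0$, and let $(w,N)$ be a
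maximizer in \eqref{dual}. Then every $X\in\cX_k$ with $\ml S,X\mr=0$
satisfies
\[
 \ml Q(S),X\mr\ge w^2-C\eps w|S|\ge-C\eps^2|S|^2.
\]
\end{prop}

\begin{proof}
Write $S=wI+P-N$ and $X=\sum t_i\pi_i$ with $t_i>0$. Here $\tr N=kw$ and
$|P|\le C|S|$. Since $0=\ml S,X\mr=\ml P,X\mr+\ml N,I-X\mr$, we have
$\ml P,\pi_i\mr=0$ for all $i$ and $XN=N$. Put $Y=P\#X$. As $S^2\ge0$,
\begin{equation}\label{three}
 \ml Q(S),X\mr\ge\ml P^\#,X\mr+2\ml Y,wI-N\mr+\ml(wI-N)^\#,X\mr.
\end{equation}

For the first term we repeat an argument of Wilking \cite{W}. The test planes
are spanned by the real and imaginary parts of the nonzero forms
$\phi=v\wedge z$, where $v,z\in\C^n$ and $v\cdot v=v\cdot z=0$ for the
bilinear product. This set of forms is invariant under $\SO(n,\C)$. Let
$\phi=\omega_1+i\omega_2$, with $\omega_1,\omega_2$ orthonormal, correspond
to $\pi_i$, and put $A=\ad_\phi$. For $x\in\so(n,\C)$ the Hermitian form of
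$P$, evaluated on $\Ad_{\exp(\zeta x)}\phi$, has a minimum at $\zeta=0$.
Taking the Laplacian in $\zeta\in\C$ shows $A^*PA\ge0$. Thus $P$ is
nonnegative on the image of $A$ and, by conjugation, on the image of
$A^*=-\bar A$. By \eqref{sharp} we conclude that
\[
 Y_i:=P\#\pi_i=\tfrac12\operatorname{Re}(A^*PA)\ge0,\qquad
 \ml P^\#,\pi_i\mr=\tfrac12\tr(PA^*PA)\ge0.
\]

We turn to the second term. On all unit vectors in the image of $\pi_i$ the
quadratic form $Y_i$ takes the same value
$y=\frac12\ml P[\omega_1,\omega_2],[\omega_1,\omega_2]\mr$. Let
$y'=\tr Y_i-2y$ be its trace on the orthogonal complement. If a unit vector
$\omega$ makes the angle $\vartheta_i$ with the image of $\pi_i$, then
\[
 \ml Y_i\omega,\omega\mr
 \le\bigl(\sqrt y\cos\vartheta_i+\sqrt{y'}\sin\vartheta_i\bigr)^2
 \le\tfrac12(1+\sin^2\vartheta_i)\tr Y_i
\]
by the Cauchy--Schwarz inequality. If $\omega$ lies in the image of $N$, then
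$X\omega=\omega$, and therefore
$\sum t_i\sin^2\vartheta_i=\frac k2-1=\frac\eps2$. Since $\tr Y_i\le C|S|$,
we get $\ml Y\omega,\omega\mr\le\frac12\tr Y+C\eps|S|$. Consequently
\[
 \ml Y,wI-N\mr\ge w\tr Y-kw\bigl(\tfrac12\tr Y+C\eps|S|\bigr)\ge-C\eps w|S|.
\]

For the third term choose a common eigenbasis of $N$ and $X$, with
eigenvalues $\nu_\alpha$ and $x_\alpha$. We have $x_\alpha=1$ whenever
$\nu_\alpha>0$, so Lemma~\ref{lem:ad} gives
\[
 \ml I\#N,X\mr=\tfrac12\sum_{\alpha\ne\beta}\nu_\alpha x_\beta
 |[\omega_\alpha,\omega_\beta]|^2\le(k-1)kw.
\]
Since $I^\#=(n-2)I$ and $N^\#\ge0$, the third term in \eqref{three} is at
least $k(n-2k)w^2\ge w^2$.
\end{proof}

\begin{lem}\label{lem:tau}
Every curvature operator $V\in\cP$ satisfies $d\tau_V(Q(V))\ge\tau(V)^2$.
\end{lem}

\begin{proof}
Put $\tau=\tau(V)\ge0$ and $H=\Ric(V)-\tau$. Then $0\le H\le\frac12\tr H$
and $\Ric(Q(V))=V*H+\tau H+\tau^2$. A unit vector $e$ realizing the minimum
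$\tau$ is an eigenvector of $H$. Let $e_1,\dots,e_{n-1}$ be an orthonormal
eigenbasis of $H$ on $e^\perp$, with eigenvalues $H_j$, and let $K_j$ be the
sectional curvature of $V$ on $e\wedge e_j$. Since $K_i+K_j\ge0$ for $i\ne j$,
\begin{equation}\label{weights}
 \textstyle\sum_jK_jh_j\ge0\qquad\text{whenever}\qquad
 0\le h_i\le\frac12\sum_jh_j\ \text{ for all }i.
\end{equation}
If $He=0$, we have to show $\sum K_jH_j\ge0$, and this follows from
\eqref{weights}.

Otherwise $He=H_0e$ with $H_0=\frac12\tr H=\sum_{j\ge1}H_j>0$. Now we have to
show that $2\sum K_jH_j$ is at most $\tr(V*H)=|H|^2+2\tau H_0$. The number
$h=|H|^2/(2H_0)$ satisfies $h\ge H_j$ for $j\ge1$ and $H_0/2\le h\le H_0$. As
$n\ge5$, we can apply \eqref{weights} to $h_j=h-H_j$. We obtain
$2\sum K_jH_j\le2h(H_0+\tau)\le|H|^2+2\tau H_0$.
\end{proof}

For the rest of this section let $n\ge4$. Let $\nu(T)$ be the trace of the
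negative part of $T$, that is, $\nu(T)=\max\{-\ml T,X\mr\mid0\le X\le I\}$.

\begin{prop}\label{prop:nu}
Let $T$ be a curvature operator with $\Ric(T)\le r$, and put $\nu=\nu(T)$.
Then
\[
 d\nu_T(Q(T))\le2r\nu+\tfrac32\nu^2.
\]
\end{prop}

\begin{proof}
Let $T=P-N$ be the decomposition into positive and negative parts. Let
$\omega_\alpha$ be an orthonormal eigenbasis of the image of $N$, with
eigenvalues $\nu_\alpha$, and let $\Pi_0$ be the projection onto this image.
A maximizer $X$ in the definition of $\nu$ satisfies $\Pi_0\le X\le I$, so
\[
 -\ml Q(T),X\mr\le-|N|^2+2\ml P\#N,I\mr-\ml N^\#,\Pi_0\mr.
\]
By \eqref{basic},
$\ml P\#N,I\mr=\ml T\#I,N\mr+\ml N^\#,I\mr\le r\nu+|N|^2+\ml N^\#,I\mr$. With
$c_{\alpha\beta}=[\omega_\alpha,\omega_\beta]$ it follows that
\begin{align*}
 -\ml Q(T),X\mr&\le2r\nu+\sum_\alpha\nu_\alpha^2+\sum_{\alpha\ne\beta}
 \nu_\alpha\nu_\beta\bigl(|c_{\alpha\beta}|^2-\tfrac12|\Pi_0c_{\alpha\beta}|^2\bigr)\\
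 &\le2r\nu+\nu^2+\sum_{\alpha,\beta}E_{\alpha\beta}\nu_\alpha\nu_\beta,
\end{align*}
where
$E_{\alpha\beta}=\bigl(|c_{\alpha\beta}|^2-\frac12|\Pi_0c_{\alpha\beta}|^2-1\bigr)_+$.
The symmetric matrix $E$ has zero diagonal and entries in $[0,1]$.

We claim that its row sums are at most $\frac32$. Fix $\alpha$, put
$J=\ad_{\omega_\alpha}$, and let $\Pi\le\Pi_0$ be the projection onto the span
of those $\omega_\beta$ with $E_{\alpha\beta}>0$. With $B=(I-\Pi)J\Pi$ we have
\[
 \sum_\beta E_{\alpha\beta}\le|J\Pi|^2-\tfrac12|\Pi J\Pi|^2-\tr\Pi
 =\tfrac12\bigl(|J\Pi|^2-\tr\Pi\bigr)+\tfrac12\bigl(|B|^2-\tr\Pi\bigr).
\]
The first bracket is at most $\Phi(J)\le2$. The operator $B-B^*$ is the mean
of $J$ and $-OJO$, where $O=2\Pi-I$ is orthogonal. By convexity
$2\Phi(B)=\Phi(B-B^*)\le2$. So the second bracket is at most $1$, and the
claim follows.

We finish as in \cite{MS}. Let $\kappa$ be the maximum of $\ml Ex,x\mr$ on the
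simplex $x_\alpha\ge0$, $\sum x_\alpha=1$. Suppose it is attained at a point
with $p$ nonzero coordinates. If $p\le2$, then $\kappa\le\frac12$. In general
$(Ex)_\alpha=\kappa$ on the support of $x$, and summation gives
$p\kappa\le\frac32$. Hence $\kappa\le\frac12$ in all cases.
\end{proof}

\begin{lem}\label{lem:ric}
With $T,r,\nu$ as above, every symmetric $Z$ satisfies
$\ml T*Z,Z\mr\le(r+\frac32\nu)|Z|^2$.
\end{lem}

\begin{proof}
Diagonalize $Z$, with eigenvalues $z_i$. Split the sectional curvatures of the
coordinate planes into positive and negative parts,
$K_{ij}=K^+_{ij}-K^-_{ij}$, with $K_{ii}=0$. Then
$\ml T*Z,Z\mr=\sum K_{ij}z_iz_j$ and $\sum_{i<j}K_{ij}^-\le\nu$. Thus
$K^-$ contributes at most $\nu|Z|^2$. Moreover $nr\ge-2\nu$, so
$r+\frac\nu2\ge0$. Put $r_i=\sum_jK_{ij}^+$. If $K_{ij}^+>0$, then
$K^-_{ij}=0$ and hence $r_i+r_j\le2r+\nu$. Summing over these pairs gives
\[
 \sum K^+_{ij}z_iz_j\le\sum K^+_{ij}\frac{\sqrt{r_ir_j}}2
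 \Bigl(\frac{z_i^2}{r_i}+\frac{z_j^2}{r_j}\Bigr)
 \le\bigl(r+\tfrac\nu2\bigr)|Z|^2.\qedhere
\]
\end{proof}

\section{Families of Invariant Cones}

A continuous family $\cC(k)\subset S^2_B(\so(n))$, $k\in[k_1,k_0]$, of closed
convex $\Or(n)$-invariant cones with nonempty interior will be called
\emph{admissible} if
\begin{enumerate}
\item every nonzero $R\in\cC(k)$ has positive scalar curvature,
\item $Q(R)$ lies in the interior of the tangent cone of $\cC(k)$ at every
nonzero $R\in\cC(k)$,
\item every nonzero $R\in\cC(k_1)$ satisfies $\mu_2(R)>0$.
\end{enumerate}
Our families are defined by concave inequalities which depend continuously on
$k$ and hold strictly at a common point. This makes them continuous and gives
them interior points.

\begin{prop}\label{prop:fam1}
For $n\ge5$ there are $\eps_0,C_n>0$ with the following property. For
$0<\eps\le\eps_0$ there is an admissible family $\cC(k)$, $k\in[2,2+\eps]$,
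such that $\cC(2+\eps)$ contains every $R$ with
$\mu_{2+\eps}(R)>C_n\eps(|\Ric_0|+\eps|R|)$.
\end{prop}

\begin{proof}
Put $b=L'\eps$, $\theta=1-Lb$ and $2a=\beta$. We shall choose first $L$, then
$L'$ large, and then $\eps_0$ so small that $\theta\ge\frac12$ and $b$ is
small in terms of $n$. The constants $C$ do not depend on these choices.
Define
\[
 F(U)=\mu_k(U)+\beta\theta\,\tau(U),\qquad
 \cC(k)=\ell_{a,b}\bigl(\{U\mid F(U)\ge0\}\bigr).
\]

Let $U\ne0$ and $F(U)\ge0$. Put $\tau=\tau(U)$, $\delta=\beta\theta\tau$ and
$S=U+\delta I$, and let $\Ric=\brho+Z$ be the Ricci tensor of $U$. Since
$\mu_k(S)\ge0$ and $\tau(S)=(1+(n-1)\beta\theta)\tau$, Lemma~\ref{lem:basic}
gives $0\le\tau\le\brho$ and
\begin{equation}\label{size}
 |S|+|U|\le C\brho\le C(\tau+\sqrt s\,).
\end{equation}
This proves (1). If $k=2$, then $S\in\cP$ and
\[
 \ell_{a,b}(U)=U+2b\Ric\wedge\id+(n-2)b^2\brho I
 \ge S+(n-2)b^2(1-\theta)\brho I,
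\]
which proves (3).

For (2), assume $F(U)=0$ and put $U'=Q(U)+D$. As $\Ric\ge0$, formula
\eqref{D1} gives $D\ge\beta\Ric\wedge\Ric+b^2sI\ge0$ for small $b$. Using
\eqref{basic} and $(\Ric-\theta\tau)\wedge(\Ric-\theta\tau)\ge0$ we find
\begin{align*}
 U'&=Q(S)-2\delta\Ric\wedge\id-(n-1)\delta^2I+D\\
   &\ge Q(S)+\bigl(b^2s-\beta\theta^2\tau^2-(n-1)\delta^2\bigr)I.
\end{align*}
So Proposition~\ref{prop:key} yields
\[
 d\mu_k(U')\ge b^2s-\beta\theta^2\tau^2-Cb^2\tau^2-C\eps^2|U|^2.
\]
By Lemma~\ref{lem:basic} we have $V=U+\eta I\in\cP$ for some
$0\le\eta\le C(b\tau+\eps|U|)$. Note that $d\tau_U=d\tau_V$,
$d\tau_U(D)\ge\tau(D)\ge0$ and $|Q(V)-Q(U)|\le C\eta|U|$. Hence
Lemma~\ref{lem:tau} gives
\[
 d\tau(U')\ge\tau^2-C(b\tau+\eps|U|)|U|.
\]
Since $\beta\theta(1-\theta)\ge Lb^2$, the two estimates add up to
\[
 dF(U')\ge b^2\bigl(L\tau^2+s-C\tau|U|\bigr)-C(\eps^2+b\eps)|U|^2.
\]
By \eqref{size} we can fix $L$ so that the first bracket is at least
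$c|U|^2$ with $c=c(n)>0$. For large $L'$ we then get $dF(U')>0$.

Finally, let $R=\ell_{a,b}(U)$ have positive scalar curvature. Then
$|Z|\le|\Ric_0(R)|$ and $0<\brho\le C|R|$, and
\begin{align*}
 F(U)&\ge\mu_k(R)-2b|Z|-\beta\brho+\beta\theta(\brho-C|Z|)\\
 &\ge\mu_k(R)-Cb|\Ric_0(R)|-CLb^2|R|.
\end{align*}
This proves the last assertion.
\end{proof}

\begin{prop}\label{prop:fam2}
Let $n\ge4$ and $1\le k_0<\frac23(n-1)$. Let $K$ be a compact set of
curvature operators on which inequality {\rm(a)} of Theorem~\ref{thm2} holds
with $k=k_0$, or assume $k_0<\frac n2$ and the same for inequality {\rm(b)}.
Then there is an admissible family $\cC(k)$, $k\in[\frac12,k_0]$, such that
$K$ lies in the interior of $\cC(k_0)$.
\end{prop}

\begin{proof}
We choose a set $\cB$ of values of $b$, a number $\gamma$ and a norm
$[\,\cdot\,]$. In case (a) let
\[
 \cB=\{b\}\ \text{ with $b$ large},\qquad\gamma=(1+\sqrt n)b,
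 \qquad[Z]=|Z|.
\]
In case (b) put $m=\sqrt{6n/(n-2k_0)}$ and
\[
 \cB=\{b_+,b_-\},\quad b_\pm=\frac{\pm m-1}{n-2},\qquad
 \gamma=\beta=\frac{m^2-1}{n-2},\qquad[Z]=\|Z\|.
\]
Here $b_+$ and $b_-$ have the same $\beta$. Given a triple
$(R,w,\zeta)\in S^2_B(\so(n))\times\R^2$ and $b\in\cB$, put
\[
 u=w+\gamma\zeta,\qquad U=\ell_{0,b}^{-1}(R),\qquad T=U-uI,
 \qquad\rho=\brho-(n-1)u.
\]
Thus $\Ric(T)=\rho+Z$, where $Z=\Ric_0(R)/(1+(n-2)b)$. The numbers $\brho$,
$\rho$, $s$ and $[Z]$ do not depend on $b\in\cB$. For a small $\delta>0$ let
$\hat\cC(k)$ be the convex cone of all triples with
\begin{equation}\label{cone}
 [Z]\le\zeta,\qquad\nu(T)\le kw,\qquad u\ge\delta\brho
 \qquad\text{for all }b\in\cB.
\end{equation}
Let $\cC(k)$ be its image under $(R,w,\zeta)\mapsto R$.

On $\hat\cC(k)$ we have $w,\zeta\ge0$ and $\tr R\ge du-kw$. Hence
$|R|+w+\zeta$ is bounded by a multiple of $\tr R$, uniformly in $k$. So the
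$\cC(k)$ are closed, vary continuously and satisfy (1). Moreover $u>0$ away
from the origin. For $k=\frac12$ and the positive $b\in\cB$ we have
$R\ge\bigl(\frac w2+(\gamma-2b)\zeta\bigr)I$ with $\gamma>2b$. This proves (3).

For (2) it suffices to find, at every nonzero point of $\hat\cC(k)$, a vector
$(Q(R),w',\zeta')$ which strictly improves each active inequality in
\eqref{cone}. With a small $\eta>0$ put
\begin{align*}
 w'&=w\bigl(2\rho+2\zeta+\tfrac32kw\bigr)+\eta u^2,\\
 \zeta'&=\zeta\bigl(2\rho+(n-2)u+\tfrac32kw+(1+2b)\zeta\bigr)+\eta u^2
   &&\text{in case (a)},\\
 \zeta'&=\zeta\bigl(2\rho+(n-2)u+2kw\bigr)-(1-2b_+)(\zeta^2-s)+\eta u^2
   &&\text{in case (b)}.
\end{align*}

\emph{The first inequality.} By \eqref{Zprime},
\[
 Z'=T*Z+(\rho+(n-2)u)Z-s-2b(Z^2-s).
\]
In case (a), Lemma~\ref{lem:ric} with $r=\rho+\zeta$ shows that the
derivative of $|Z|$ is at most $\zeta'-\eta u^2$ when $|Z|=\zeta$. In case
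(b) the inequality says that $H=\zeta+Z\ge0$ for both values of $b$. Let $e$
be a unit vector with $He=0$. From $0\le H\le2\zeta$ we get
$(T*H)(e,e)\ge-2\zeta\nu(T)\ge-2k\zeta w$. Since $T*Z=T*H-\zeta(\rho+Z)$,
\[
 Z'(e,e)\ge-\zeta\bigl(2\rho+(n-2)u+2kw\bigr)+(1-2b)(\zeta^2-s).
\]
As $s\le\zeta^2$ and $b\le b_+$, it follows that $H'(e,e)\ge\eta u^2>0$.

\emph{The second inequality.} By \eqref{basic} and \eqref{D2},
\[
 T'\ge Q(T)+2u\,Z\wedge\id+\beta\,Z\wedge Z
 +\bigl(2u\rho+(n-1)u^2+(\beta-2b^2)s-u'\bigr)I.
\]
In case (a) we use $Z\wedge\id\ge-\zeta I$, $Z\wedge Z\ge-\frac12\zeta^2I$
and $\beta\ge2b^2$. In case (b) we use
\[
 2u\,Z\wedge\id+\beta\,Z\wedge Z=2w\,Z\wedge\id+\beta\,H\wedge H-\beta\zeta^2I
 \ge-(2w\zeta+\beta\zeta^2)I.
\]
Inserting $u'=w'+\gamma\zeta'$ we obtain
\[
 T'\ge Q(T)+\Bigl(\bigl(n-1-\tfrac32k\bigr)w^2+E-(1+\gamma)\eta u^2\Bigr)I,
\]
where, in cases (a) and (b) respectively,
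\begin{align*}
 E&=\bigl((n-\tfrac32k)\gamma-4\bigr)w\zeta
   +\bigl(\gamma^2-(3+2b)\gamma-\tfrac12\beta\bigr)\zeta^2,\\
 E&=\bigl((n-2k)\beta-4\bigr)w\zeta+\beta^2\zeta^2-2b^2s-2\beta b_+(\zeta^2-s).
\end{align*}
In the first line $n-\frac32k>1$, and the coefficient of $\zeta^2$ is
$\frac n2b^2+O(b)$. In the second line $(n-2k)\beta>4$ and $0\le s\le\zeta^2$.
Moreover $\beta^2>2b^2$ and $\beta>2b_+$, because $m>\sqrt6>1+\sqrt2$. In
both cases $E\ge c\zeta^2$ with $c>0$. Since $k\le k_0<\frac23(n-1)$, we get
$T'\ge Q(T)$ for small $\eta$. If $\nu(T)=kw$, then Proposition~\ref{prop:nu}
gives
\[
 d\nu_T(T')\le kw\bigl(2\rho+2\zeta+\tfrac32kw\bigr)<kw'.
\]

\emph{The third inequality.} We have $u'=2\brho u+O(u^2)$ and
$\brho'=\brho^2+O(u^2)$, with constants independent of $\delta$. If
$u=\delta\brho$, then $u'-\delta\brho'=\delta\brho^2(1-O(\delta))>0$ for
small $\delta$. This proves (2).

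It remains to show that $K$ lies in the interior of $\cC(k_0)$. Given $R$, put
\[
 \gamma'=\gamma+2\max_{\cB}|b|,\qquad\zeta=[Z],\qquad
 \lambda=\lambda_{\lceil k_0\rceil}(R),\qquad w=\lambda-\gamma'\zeta.
\]
Then $T\ge R-\lambda I$, so $\nu(T)\le k_0(\lambda-\sigma_{k_0}(R))$. Hence
\eqref{cone} holds as soon as $\sigma_{k_0}(R)-\gamma'\zeta\ge\delta\brho>0$.
In the two cases,
\[
 \gamma'\zeta\le\frac{3+\sqrt n}{n-2}|\Ric_0|\qquad\text{and}\qquad
 \gamma'\zeta=\frac{(m+1)^2}{m(n-2)}\|\Ric_0\|\le\frac{2m}{n-2}\|\Ric_0\|.
\]
As $2\sqrt6<5$, the required inequality holds on a neighborhood of $K$ if
$\delta$ is small.
\end{proof}

\section{From an Admissible Family to a Pinching Set}

In this section a \emph{pinching set} is a closed convex $\Or(n)$-invariant
set of curvature operators, invariant under $dR/dt=Q(R)$, in which for each
$\delta<1$ the operators that are not $\delta$-pinched form a bounded subset.
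If a compact manifold of positive scalar curvature has its curvature
operators in a pinching set, then the normalized Ricci flow converges to a
metric of constant positive curvature, see \cite[Section 5]{H2},
\cite[Section 5]{BW} and \cite[Section 4]{B1}.

\begin{prop}\label{prop:conv}
Let $\cC(k)$, $k\in[k_1,k_0]$, be admissible. If the curvature operators of a
compact manifold lie in the interior of $\cC(k_0)$, then the normalized Ricci
flow converges to a metric of constant positive curvature.
\end{prop}

\begin{proof}
By continuity the curvature operators lie in $\cC(k')\cap\{\tr R\le h_0\}$
for some $k'\in(k_1,k_0)$ and some $h_0$. Also $\mu_2>0$ on
$\cC(k'')\setminus\{0\}$ for some $k''\in(k_1,k')$. Properties (1) and (2)
are the hypotheses of \cite[Theorem 4.1]{BW}. That theorem provides a closed
convex $\Or(n)$-invariant set $F\supset\cC(k')\cap\{\tr R\le h_0\}$, invariant
under the differential equation, such that $F\setminus\cC(k'')$ is bounded.

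For large $h>h_0$ the slice $F\cap\{\tr R=h\}$ is a compact subset of the
open PIC1 cone. Brendle showed that every such compact set lies in a pinching
set $F'$, see \cite[Section 4]{B1}. Consider
\[
 \bigl(F\cap\{\tr R\le h\}\bigr)\cup(F\cap F').
\]
A segment or trajectory in $F$ which leaves the first part passes through the
slice, and so through $F'$. Hence the union is convex and invariant. Its
first part is bounded, so it is a pinching set.
\end{proof}

\section{Proof of the Convergence Theorems}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By \cite{B1} we may assume $\eps>0$. Since $\mu_k(R)\le|R|$, both hypotheses
are void for $\eps>\eps_0$ if $C_n$ is large. So let
$\eps\le\eps_0\le\frac14$. Part (a) is an open condition and follows from
Propositions~\ref{prop:fam1} and~\ref{prop:conv}.

For (b) we show that the flow becomes PIC1. Put $\Lambda=\max_M|R|$ and
choose $c_1=c_1(n)$ with $|Q(R)|\le c_1|R|^2$. For $0\le t\le t_0=1/(2c_1\Lambda)$
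put
\[
 k(t)=2+\eps(1-t/t_0),\qquad h(t)=C_1\eps^2\Lambda(2-t/t_0),
\]
\[
 F_t=\bigl\{R\bigm||R|\le\Lambda/(1-c_1\Lambda t),\ \mu_{k(t)}(R)\ge h(t)\bigr\}.
\]
We claim that for large $C_1=C_1(n)$ solutions of $dR/dt=Q(R)$ stay in these
convex sets. The norm bound is clearly preserved. Put $S=R-hI$ and
$f=k\mu_k(S)$, and suppose $f(t)=0$. Then $|S|\le C\Lambda$, and $Q(R)\ge Q(S)$
because $\Ric(S)\ge0$. Let $(w,N)$ be a maximizer in \eqref{dual} for $S(t)$,
and let $X_\delta\in\cX_{k(t+\delta)}$ be a minimizer for $S(t+\delta)$. Then
\[
 \ml S(t),X_\delta\mr\ge k(t+\delta)w-\tr N=\delta k'w.
\]
Every limit of the $X_\delta$ as $\delta\downarrow0$ is a minimizer for
$S(t)$. By Proposition~\ref{prop:key}, the lower right derivative of $f$ at
$t$ is therefore at least
\[
 k'w+w^2-C\eps\Lambda w-kh'\ge-C\eps^2\Lambda^2+4c_1C_1\eps^2\Lambda^2>0.
\]
This proves the claim.

If $C_n\ge2C_1$, the curvature operators of $g$ lie in $F_0$. Under the Ricci
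flow $\partial_tR=\Delta R+2Q(R)$. By the maximum principle for time dependent
convex sets \cite{CL}, the flow exists up to time $t_0/2$, and its curvature
operators then lie in $F_{t_0}$. So $\mu_2>0$ at that time, and Brendle's
theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The inequalities are strict and $M$ is compact. After decreasing $k$ slightly
we may assume $k<\frac23(n-1)$. Now apply Propositions~\ref{prop:fam2}
and~\ref{prop:conv}.
\end{proof}

\section{A Neckpinch with $k$-positive Curvature Operator}

The classical neckpinches \cite{AK} are rotationally symmetric. Our example
is instead a thin tube with two-dimensional spherical fibers, whose radius has
two local maxima.

\begin{proof}[Proof of Theorem~\ref{thm3}]
We may assume $k=2+\eps$ with $0<\eps\le1$.

\emph{The metric.} On a hemisphere of the unit sphere $(\Sph^{n-2},g_0)$ use
the coordinates $x=(x_1,x')\in\R\times\R^{n-3}$ given by orthogonal
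projection. The Hessian of a function $p$ is then
$\nabla^2p=D^2p-(x\cdot Dp)g_0$. For $p=-x_1^4-(1+2x_1^2)|x'|^2$ we get
\[
 \nabla^2p(\xi,\xi)=-(12x_1^2+2|x'|^2)\xi_1^2-2|\xi'|^2
 +O\bigl(|x|^4\xi_1^2+|x|^2|\xi||\xi'|\bigr).
\]
So on a small ball $|x|\le\kappa$ the function $u=c+\delta x_1^2+p$ satisfies
\begin{equation}\label{hess}
 \nabla^2u(\xi,\xi)\le(2\delta-|x|^2)\xi_1^2-|\xi'|^2.
\end{equation}
Choose $c\in(0,\frac18]$ small and then $\delta\in(0,c\eps/4)$ small, so that
$u<0$ for $|x|=\kappa$ and $c/2\le u\le2c$ for $|x|^2\le2\delta$. For $r>0$
consider
\[
 M_r=\bigl\{(x,y)\in\Sph^{n-2}\times\R^3\bigm||x|<\kappa,\ |y|^2=r^2u(x)\bigr\}
\]
with the induced metric. Since $2u-x\cdot Du>0$, every ray from the origin in
the coordinates $(x,y)$ meets $M_r$ once and transversally. Thus $M_r$ is
diffeomorphic to $\Sph^n$.

Where $|x|^2>2\delta$, the function $|y|^2-r^2u$ is strictly convex by
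\eqref{hess}. There the curvature operator is positive by the Gauss equation.
Where $|x|^2\le2\delta$, the metric is the warped product
$h_r+r^2\varphi^2g_{\Sph^2}$ with $\varphi=\sqrt u$ and
$h_r=g_0+r^2d\varphi^2$. Its curvature operator has the following eigenvalues:
\begin{itemize}
\item those of $h_r$, which tend to $1$ as $r\to0$,
\item the number $(1-r^2|\nabla\varphi|^2)/(r^2u)$, which tends to infinity,
\item those of $-\nabla^2\varphi/\varphi$, taken with respect to $h_r$, each
twice.
\end{itemize}
With respect to $g_0$ we have $-\nabla^2\varphi/\varphi\ge-\nabla^2u/(2u)$. By
\eqref{hess} this form is at least $-(2\delta/c)g_0$, and at least $g_0$ on
the hyperplane $\xi_1=0$. Therefore
$\lambda_1+\lambda_2+\eps\lambda_3\ge\eps-4\delta/c-o(1)$, and $M_r$ is
$k$-positive for small $r$.

\emph{The singular time.} Let $t_r$ be the maximal existence time of the Ricci
flow on $M_r$. The flow is invariant under $\Or(3)$ and under
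$x_1\mapsto-x_1$. On $\{y\ne0\}$ it is a warped product
$h(t)+f^2g_{\Sph^2}$. The function $U=f^2$ is smooth on $M_r$, being half the
sum of the squared lengths of the three standard Killing fields. The Ricci
flow equation gives
\[
 \partial_tU=\Delta_hU-2=\Delta U-4|\nabla f|^2-2\le\Delta U-2.
\]
Let $\psi$ solve $\partial_t\psi=\Delta\psi$ along the flow with
$\psi(0)=x_1$. From $(\partial_t-\Delta)|\nabla\psi|^2=-2|\nabla^2\psi|^2$ we
get $|\nabla\psi|\le1$, and so $(\partial_t-\Delta)\psi^2\ge-2$. Since
$u\le c+\delta x_1^2$, the maximum principle yields
\[
 U\le r^2(c+\delta\psi^2)-2(1-r^2\delta)t.
\]
At a point with $x=0$ we have $U>0$, and $\psi=0$ by symmetry. Hence
$\limsup_{r\to0}t_r/r^2\le c/2$.

\emph{A point of bounded curvature.} Let $p_r\in M_r$ lie over
$x=(\sqrt{\delta/2},0)$, where $u=c_*:=c+\delta^2/4$. Rescale the flows
parabolically by $r^{-2}$. For small $r$ their maximal times are then less
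than $t_*=(c+c_*)/4<c_*/2$. Let $\Sigma(t)$ be the shrinking cylinder
$\R^{n-2}\times\Sph^2(\sqrt{c_*-2t})$. As $r\to0$, the initial metrics based
at $p_r$ converge smoothly to $\Sigma(0)$.

We use Perelman's pseudolocality theorem \cite[Section 10.3]{Pe} in the form
of \cite{PL}. It states that a curvature bound and a lower volume bound on a
ball give a curvature bound at its center for a definite time, as long as the
compact flow exists. So there are $\theta,\Lambda>0$ with the following
property. If at a time $t\le t_*$ a unit ball is sufficiently close to a unit
ball in $\Sigma(t)$, then $|R|\le\Lambda$ at its center during
$[t,t+\theta]$, as long as the flow exists.

Suppose that for a sequence $r\to0$ the curvature at $p_r$ is unbounded in
time. We show by induction on $j$ that, along a subsequence, the flows exist
beyond time $j\theta$ and converge at that time to $\Sigma(j\theta)$. If this
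holds for $j$, then $|R|\le\Lambda$ on larger and larger balls around $p_r$
during $[j\theta,(j+1)\theta]$, as long as the flows exist. By our assumption
they must exist beyond $(j+1)\theta$, so $(j+1)\theta<t_*$. By Shi's local
estimates \cite{Sh} and Hamilton's compactness theorem \cite{H3}, a
subsequence converges on this interval to a complete flow of bounded curvature
starting at $\Sigma(j\theta)$. By uniqueness \cite{CZ} the limit is
$\Sigma(t)$. This completes the induction and gives $j\theta<t_*$ for all $j$,
which is absurd.

So for small $r$ the curvature at $p_r$ stays bounded, while the maximal
curvature tends to infinity as $t\to t_r$.
\end{proof}

\begin{rem}\label{rem}
Let $W$ be the Weyl operator with eigenvalues $2,-1,-1$ on
$\Lambda^2_+\R^4\subset\Lambda^2\R^n$ which vanishes on the orthogonal
complement. Put $R_t=I+tW$ for $t\ge0$. Then
\[
 \Ric_0(R_t)=0,\qquad Q(R_t)=(n-1)I+3t^2W,\qquad\sigma_k(R_t)=1-2t/k
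\]
for $2\le k\le d-1$.
\begin{enumerate}
\item[1.] The operator $R_t$ has some negative isotropic curvatures if $t>1$,
and some negative sectional curvatures if $t>2$. It satisfies the hypotheses
of Theorem~\ref{thm2} for $t<k/2$. It satisfies those of Theorem~\ref{thm1}
for $t\le1+\eps/4$ if $\eps>0$ is small. These operators occur on actual
examples. In normal coordinates on the round sphere, add
$-\frac t3\chi(|x|)W_{ipjq}x^px^q$ to $g_{ij}$. Here $\chi$ is a cutoff
function with small support, equal to $1$ near $0$, for which $|x|\chi'$ and
$|x|^2\chi''$ are small. The new metric has curvature operator $R_t$ at the
origin, and all its curvature operators are close to the segment from $I$ to
$R_t$.
\item[2.] For $t=\frac{n-1}3$ the ray through $R_t$ is a trajectory of
Hamilton's equation, and $R_t$ is $k$-positive for all $k>\frac23(n-1)$. So
for such $k$ no pinching set contains a ray segment $\{sR_t\mid 0<s\le1\}$,
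whatever bound one imposes on $\Ric_0$. For $n=4$ this operator is that of
$\C P^2$. Hence in dimension four Theorem~\ref{thm1} fails and the range in
Theorem~\ref{thm2}(a) is optimal.
\item[3.] We do not claim that the constants in Theorem~\ref{thm2} are
optimal, and we do not know whether the term $|\Ric_0|$ can be omitted in
Theorem~\ref{thm1}(a). Theorem~\ref{thm3} concerns convergence only. We have
not decided whether $3$-positivity alone forces a compact manifold of
dimension $n\ge5$ to be diffeomorphic to a space form.
\end{enumerate}
\end{rem}

\begin{thebibliography}{BCW}
\bibitem[AK]{AK} S.~Angenent, D.~Knopf, \emph{An example of neckpinching for
Ricci flow on $S^{n+1}$}, Math. Res. Lett. 11 (2004).
\bibitem[BCW]{BCW} R.~Bamler, E.~Cabezas-Rivas, B.~Wilking, \emph{The Ricci
flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).
\bibitem[BW]{BW} C.~B\"ohm, B.~Wilking, \emph{Manifolds with positive
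curvature operators are space forms}, Ann. of Math. 167 (2008).
\bibitem[B1]{B1} S.~Brendle, \emph{A general convergence result for the Ricci
flow in higher dimensions}, Duke Math. J. 145 (2008).
\bibitem[B2]{B2} S.~Brendle, \emph{Ricci flow with surgery on manifolds with
positive isotropic curvature}, Ann. of Math. 190 (2019).
\bibitem[BS]{BS} S.~Brendle, R.~Schoen, \emph{Manifolds with $1/4$-pinched
curvature are space forms}, J. Amer. Math. Soc. 22 (2009).
\bibitem[BT]{BT} S.~Brendle, R.~Tsiamis, \emph{Ricci flow on manifolds with
positive isotropic curvature in all dimensions}, arXiv:2610.02325.
\bibitem[CZ]{CZ} B.-L.~Chen, X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on
complete noncompact manifolds}, J. Differential Geom. 74 (2006).
\bibitem[CL]{CL} B.~Chow, P.~Lu, \emph{The maximum principle for systems of
parabolic equations subject to an avoidance set}, Pacific J. Math. 214 (2004).
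\bibitem[G]{G} J.~Ge, \emph{DDVV-type inequality for skew-symmetric matrices
and Simons-type inequality for Riemannian submersions}, Adv. Math. 251 (2014).
\bibitem[H1]{H1} R.~Hamilton, \emph{Three-manifolds with positive Ricci
curvature}, J. Differential Geom. 17 (1982).
\bibitem[H2]{H2} R.~Hamilton, \emph{Four-manifolds with positive curvature
operator}, J. Differential Geom. 24 (1986).
\bibitem[H3]{H3} R.~Hamilton, \emph{A compactness property for solutions of
the Ricci flow}, Amer. J. Math. 117 (1995).
\bibitem[Hu]{Hu} G.~Huisken, \emph{Ricci deformation of the metric on a
Riemannian manifold}, J. Differential Geom. 21 (1985).
\bibitem[LP]{LP} X.~Li, P.~Petersen, \emph{Tachibana's theorem revisited},
arXiv:2609.36226.
\bibitem[L1]{PL} P.~Lu, \emph{A local curvature bound in Ricci flow}, Geom.
Topol. 14 (2010).
\bibitem[L2]{ZL} Z.~Lu, \emph{Normal scalar curvature conjecture and its
applications}, J. Funct. Anal. 261 (2011).
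\bibitem[Ma]{Ma} C.~Margerin, \emph{Pointwise pinched manifolds are space
forms}, Proc. Sympos. Pure Math. 44 (1986).
\bibitem[MS]{MS} T.~Motzkin, E.~Straus, \emph{Maxima for graphs and a new
proof of a theorem of Tur\'an}, Canad. J. Math. 17 (1965).
\bibitem[Ni]{Ni} S.~Nishikawa, \emph{Deformation of Riemannian metrics and
manifolds with bounded curvature ratios}, Proc. Sympos. Pure Math. 44 (1986).
\bibitem[Pe]{Pe} G.~Perelman, \emph{The entropy formula for the Ricci flow and
its geometric applications}, arXiv:math/0211159.
\bibitem[PW]{PW} P.~Petersen, M.~Wink, \emph{New curvature conditions for the
Bochner technique}, Invent. Math. 224 (2021).
\bibitem[Sh]{Sh} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian
manifolds}, J. Differential Geom. 30 (1989).
\bibitem[W]{W} B.~Wilking, \emph{A Lie algebraic approach to Ricci flow
invariant curvature conditions and Harnack inequalities}, J. Reine Angew.
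Math. 679 (2013).
\end{thebibliography}
\end{document}
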